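\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsfonts}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}

\def\R{{\mathbb R}}
\def\C{{\mathbb C}}
\def\Z{{\mathbb Z}}
\def\HH{{\mathbb H}}
\def\W{{\cal W}}
\def\I{{\cal I}}
\def\RR{{\cal R}}
\def\db{\bar\partial}
\def\res{{\mathrm{res}\,}}
\def\diag{{\mathrm{diag}}}
\def\Re{{\mathrm{Re}\,}}
\def\la{\langle}
\def\ra{\rangle}
\def\qed{\hfill$\Box$\medskip}

\begin{document}

\title{Davey--Stewartson deformations of tori:\\
existence for all time and the optimal bound $8\pi$}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\section{Introduction}
\label{sec1}

A conformal map of a surface into $\R^4$ is encoded by two spinors which solve
Dirac equations with a common complex potential $u$ \cite{PP,K}.
Konopelchenko \cite{K} noticed that an evolution of $u$ by the
Davey--Stewartson (DS) hierarchy moves the spinors and hence the surface.
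His construction is local. For a torus one has to ask whether the surface
stays closed and how long the deformation exists.

Taimanov answered the first question for the modified Novikov--Veselov flow of
tori in $\R^3$ \cite{T1}, and in \cite{T} for the flows DS$_2$ and DS$_3$ in
$\R^4$. With a suitable normalization of the nonlocal terms, these two flows
keep a torus closed and conserve the Willmore functional
$\W=\int|{\bf H}|^2d\mu$, which equals $4\pi$ for a round sphere. Higher flows
are not treated in \cite{T}, and the existence of solutions is assumed there.
A M\"obius invariant description of the lowest flows is given in \cite{BPP};
see also \cite{Bo1,Bo2}. The M\"obius invariance of the Floquet multipliers is
proved in \cite{GS,GT}. On the analytic side, the periodic DS$_2$ equation is
known to be locally well-posed \cite{G,LZ}. The global results for large data
\cite{NRT,NPT} concern the plane and the defocusing sign, whereas surfaces
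lead to the focusing one. We know of no existence theorem for the periodic flows
of arbitrary order, and of no theorem on existence for all time for an open
set of tori.

We answer both questions for the whole hierarchy:

\begin{itemize}
\item
every flow exists, uniquely and at least for a short time, on every smooth
torus with trivial normal bundle; it keeps the torus closed, conserves $\W$
and the spectral curve, and commutes with M\"obius transformations
(Theorem \ref{local});

\item
{\sl if $\W\le 8\pi$, then every flow exists for all $t\in\R$ as a smooth
family of embedded tori in $S^4$} (Theorem \ref{global});

\item
{\sl the constant $8\pi$ is optimal for every flow of order $n\ge2$}: there are
tori with $\W$ arbitrarily close to $8\pi$ which acquire a branch point in
finite time (Theorem \ref{sharp});

\item
a smooth periodic solution of any equation of the focusing hierarchy can blow up
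only by concentrating at least $\pi$ of the mass $\int|u|^2dxdy$ at a point;
in particular, solutions of mass less than $\pi$ are global
(Theorem \ref{cauchy}).
\end{itemize}

We do not discuss whether the flows can be continued in a weak sense through
all singularities above $8\pi$.

Several ideas are taken from earlier work. We write the flows as residues of the
infinitesimal Darboux transformations of Grinevich and Taimanov \cite{GT}.
The description of the spectral curve at infinity by small handles goes back
to Krichever \cite{Kr}. For $L^2$ potentials it was developed by Schmidt
\cite{S}, who also found the role of the threshold $4\pi$ for weak limits and for
the compactness of isospectral sets. Parts (a) and (c) of our Proposition
\ref{iso} are versions of his results, and we include proofs. Part (b)
bounds all derivatives of an isospectral potential. It is a two-dimensional
analogue of the relation between gap lengths and smoothness (see \cite{DM}), and
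uses an estimate of the kind employed in \cite{NRT}. The solutions are then
obtained by the method of commuting flows of Killip and Vi\c{s}an \cite{KV}.

\section{The representation of tori and formulas for all flows}
\label{sec2}

Let $T=\C/\Lambda$. We write $\la f\ra$ for the mean value over $T$ and
$\|f\|_p=\la|f|^p\ra^{1/p}$. The operators $\partial^{-1},\db^{-1}$ on $T$ kill
constants and take values in functions with zero mean. Put
$j(x_1,x_2)^t=(-\bar x_2,\bar x_1)^t$ and $X^j=jXj^{-1}$. We identify $\R^4$ with
the quaternions $\HH$, i.e. with the $2\times2$ matrices such that $X^j=X$.
For a column $\psi$ and a row $\varphi$, let $\hat\psi$ be the quaternion with
first column $\psi$, and $\hat\varphi$ the quaternion with first row $\varphi$. Put
$$
L=\begin{pmatrix}\db&-\bar u\\ u&\partial\end{pmatrix},\qquad
Z=\begin{pmatrix} i\,dz&0\\ 0&-i\,d\bar z\end{pmatrix}.
$$
Then $L^j=L$ and $Z^j=Z$. Differential operators act on rows by formal transposition, so that
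\begin{equation}
\label{green}
\db(\varphi_1\psi_1)+\partial(\varphi_2\psi_2)=\varphi(L\psi)-(\varphi L)\psi .
\end{equation}
In particular, the form $\varphi Z\psi$ is closed if $L\psi=0$ and $\varphi L=0$.

By a {\it representation} with character $\chi:\Lambda\to\R^*$ we mean smooth
functions $u:T\to\C$, $S:T\to\HH$, and $\psi,\varphi\not\equiv0$ on $\C$ such that
$$
L\psi=0,\qquad \varphi L=0,\qquad dS=\hat\varphi Z\hat\psi,
$$
$$
\psi(z+\gamma)=\chi(\gamma)\psi(z),\qquad
\varphi(z+\gamma)=\chi(\gamma)^{-1}\varphi(z)\qquad(\gamma\in\Lambda).
$$
These are the Weierstrass formulas of \cite[Proposition 1]{T}, with
$S_{11}=x^1-ix^2$ and $S_{21}=-i(x^3-ix^4)$. Thus $S$ is conformal, its metric is
$|\psi|^2|\varphi|^2|dz|^2$, and
$$
|{\bf H}|^2d\mu=4|u|^2dxdy .
$$
We allow zeros of $\psi$ and $\varphi$. By Carleman's similarity principle, near
a zero $z_0$ the vector $(\psi_1,\bar\psi_2)$ is a power of $z-z_0$ times a nonvanishing
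function of class $W^{1,p}$, $p>2$, and the same holds for $\varphi$. So $S$ is a branched conformal immersion
with square integrable second fundamental form. A {\it constant gauge} is the
change $\psi\to g\psi$, $\varphi\to\varphi g^{-1}$, $L\to gLg^{-1}$ with
$g=\diag(c,\bar c)$, $c\in\C^*$. It does not affect $S$.

\begin{proposition}
\label{rep}
A conformal immersion $S:T\to\R^4$ has a representation if and only if its
normal bundle is trivial. The representation is determined by $S$ and $\chi$
up to a constant gauge.
\end{proposition}

{\sc Proof.} Locally $dS=\hat\varphi Z\hat\psi$, where $\psi$ is unique up to a factor
$\diag(f,\bar f)$, and $G_\psi=(\psi_1:\bar\psi_2)$ is a component of the Gauss map
\cite[\S3]{T}. On a torus, $\deg G_\psi$ is up to sign half the Euler number of the
normal bundle \cite{HO}. A representation lifts $G_\psi$ to a nonvanishing section
of a flat bundle, so it forces $\deg G_\psi=0$.

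Conversely, if the degree is zero, there is a periodic nonvanishing lift
$(s_1,\bar s_2)$. The equations
\begin{equation}
\label{lift}
(\db+p)s_1=\bar u's_2,\qquad (\db+p)\bar s_2=-\bar u'\bar s_1
\end{equation}
determine periodic functions $p,u'$ uniquely. Put
$g=\db^{-1}p+2\Re(\la p\ra\bar z)$ and $\psi=(e^gs_1,e^{\bar g}s_2)^t$.
Then $L\psi=0$ for the periodic potential $u=e^{\bar g-g}u'$, and $\psi$ has real
multipliers. Define $\varphi$ by $dS=\hat\varphi Z\hat\psi$. By (\ref{green}),
$\varphi L=0$.

If two representations differ by $\diag(f,\bar f)$, the uniqueness of $p$ in
(\ref{lift}) gives $\db f=0$. If their characters agree, $f$ is periodic and
hence constant.\qed

{\sc Remark.} Theorem 3 of \cite{T} is stated without the condition on the normal
bundle, but its proof uses a periodic lift of $G_\psi$. The need for this
condition is noted in \cite{Bo2}.

\medskip

Let $L_{\lambda,\kappa}$ be obtained from $L$ by the substitution
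$\partial\to\partial+\lambda$, $\db\to\db+\kappa$. For smooth $u$ the relations
$$
m_2=-(\lambda+\partial)^{-1}(um_1),\qquad h=\la\bar um_2\ra,\qquad
m_1=1+\db^{-1}(\bar um_2-hm_1)
$$
recursively define formal series in $\lambda^{-1}$ with periodic coefficients.
They give the unique solution of $L_{\lambda,h}m=0$ with $h=O(\lambda^{-1})$ independent of $z$,
$m=(1,0)^t+O(\lambda^{-1})$ and $\la m_1\ra=1$. In the same way there is a
row $m^\vee=(1,0)+O(\lambda^{-1})$ with $m^\vee L_{\lambda,h}=0$. The series $h$
is the same for both, as one sees by pairing the two equations. We normalize $m^\vee$ by
$\la m_1^\vee m_1\ra=1$ and put
$$
\Psi=e^{\lambda z+h\bar z}m,\qquad \Phi=e^{-\lambda z-h\bar z}m^\vee .
$$
On expressions $e^{\pm(\lambda z+h\bar z)}f$ the operator $\partial$ has a formal inverse
$J$, which acts on $f$ as the series $(\partial\pm\lambda)^{-1}$. Hence, given a
representation, there are a unique column $\alpha$ and a unique row $\beta$ of this form
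such that
$$
d\alpha=\hat\varphi Z\Psi,\qquad d\beta=\Phi Z\hat\psi .
$$
Their first entries are $iJ(\varphi_1\Psi_1)$ and $iJ(\Phi_1\psi_1)$.

Fix a complex polynomial $P(\lambda)$ of degree $n$. Let $\res$ denote the coefficient of
$\lambda^{-1}$, and for a matrix series $X$ put
$$
\RR(X)=i\,\res(PX)+\bigl(i\,\res(PX)\bigr)^j\in\HH .
$$
The operation $\RR$ commutes with left and right multiplication by quaternions.
The {\it $P$-flow} is the system
\begin{equation}
\label{flow}
u_t=-i\,\RR(\Psi\Phi)_{21},\quad \hat\psi_t=\RR(\Psi\beta),\quad
\hat\varphi_t=\RR(\alpha\Phi),\quad S_t=\RR(\alpha\beta).
\end{equation}
Its first equation reads
\begin{equation}
\label{ds}
u_t=X_P(u):=\res(Pm_2m_1^\vee)+\overline{\res(Pm_1m_2^\vee)}
=-P(-\partial)u+\bar P(\db)u+\dots
\end{equation}
The next two are $\psi_t=A\psi$ and $\varphi_t=-\varphi B$. Here $A=A^++(A^+)^j$ and
$B=B^++(B^+)^j$ are differential operators with periodic coefficients, given by
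\begin{equation}
\label{AB}
A^+f=-\res P\,\Psi J(\Phi_1f_1),\qquad
B^+f=-\res P\,\bigl(\Psi_1J(\Phi f),\,0\bigr)^t .
\end{equation}
Up to terms of order less than $n$, we have $A=\diag(P(\partial),\bar P(\db))$.

\begin{proposition}
\label{triple}
If $u$ solves (\ref{ds}), then $L_t+LA=BL$. For every representation the function
$\RR(\alpha\beta)$ is periodic, and
$$
d\,\RR(\alpha\beta)=\RR(\alpha\Phi)Z\hat\psi+\hat\varphi Z\,\RR(\Psi\beta).
$$
\end{proposition}

{\sc Proof.} For any column $f$ put $\omega=J(\Phi_1f_1)$. By (\ref{green}),
$\db\omega=J(\Phi Lf)-\Phi_2f_2$. Therefore
$$
L(\Psi\omega)=\begin{pmatrix}\Psi_1\db\omega\\ \Psi_2\partial\omega\end{pmatrix}
=\begin{pmatrix}\Psi_1J(\Phi Lf)\\0\end{pmatrix}
-\begin{pmatrix}0&\Psi_1\Phi_2\\-\Psi_2\Phi_1&0\end{pmatrix}f .
$$
Applying $-\res P$ and adding the $j$-conjugate identity, we get $LA=BL-L_t$.
In $\alpha\beta$ the exponential factors cancel, and so do the multipliers of $\varphi$ and $\psi$. The last
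formula is the Leibniz rule for $d(\alpha\beta)$.\qed

So (\ref{ds}) is given by a Manakov triple of the shape which defines DS$_n$ in \cite{T},
and our formulas fix all constants in its nonlocal terms. Computing the first terms of
$m$ and $m^\vee$, one finds for $P=-i\lambda^2$ and $P=\lambda^3$ the equations
\begin{align*}
u_t&=i(u_{zz}+u_{\bar z\bar z}+2(v+\bar v)u),\\
u_t&=u_{zzz}+u_{\bar z\bar z\bar z}+3(vu_z+\bar vu_{\bar z})+3(w+w')u,
\end{align*}
where $v=\partial\db^{-1}|u|^2$, $w=\partial\db^{-1}(\bar uu_z)$ and
$w'=\db\partial^{-1}(\bar uu_{\bar z})$. These are DS$_2$ and DS$_3$ with
exactly the normalizations of \cite{T}.

\section{The spectral curve near infinity}
\label{sec3}

For $u\in L^2(T)$ let $\Gamma(u)$ be the set of $(\lambda,\kappa)\in\C^2$ for which
$L_{\lambda,\kappa}$ has a nontrivial kernel in $W^{1,4/3}(T)\subset L^4(T)$.
This is the spectral curve, written in terms of quasimomenta. Let $\Lambda^*$ be the lattice of those
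$\xi\in\C$ for which $e_\xi=e^{\xi z-\bar\xi\bar z}$ is periodic, and put
$\hat f(\xi)=\la fe_{-\xi}\ra$ for scalar functions $f$. The convolution kernel $k$ of $\db^{-1}$ is
$O(1/|z|)$. Fix $\rho>0$ such that $4\rho\|k\|_1\le1$ and $|\xi|>4\rho$ for all
nonzero $\xi\in\Lambda^*$.

Let $\xi\in\Lambda^*$ and $|a|,|b|\le2\rho$. Put $\lambda=b-\xi$, $\kappa=a$ and
$m=(\tilde m_1,e_\xi\tilde m_2)^t$. Then $L_{\lambda,\kappa}$ acts on $\tilde m$ as
$\diag(\db+a,\partial+b)+V_u$, where
$$
V_f=\begin{pmatrix}0&-\bar fe_\xi\\ fe_{-\xi}&0\end{pmatrix}.
$$
Let $G$ be the inverse of $\diag(\db+a,\partial+b)$ on functions with zero mean,
extended by zero to constants. Put
$$
q_f(\xi)=\|\partial^{-1}(fe_{-\xi})\|_4+\|\db^{-1}(fe_{-\xi})\|_4 .
$$
By the choice of $\rho$, the $L^4$ norms of $G$ and of its transpose applied to the
function $V_f$ are at most $Cq_f(\xi)$. By the Sobolev inequality, the operator
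$GV_f$ has norm at most $C\|f\|_2$ on $L^4$.

\begin{lemma}
\label{small}
We have $\|q_f\|_{\ell^4(\Lambda^*)}\le C\|f\|_2$. Moreover, uniformly in $a,b$ and for $f,g$ in a
compact subset of $L^2$, we have $\|GV_fGV_g\|_{L^4\to L^4}\to0$ as $\xi\to\infty$,
and $\|q_f\|_{\ell^4(|\xi|\ge N)}\to0$ as $N\to\infty$.
\end{lemma}

{\sc Proof.} The numbers $\db^{-1}(fe_{-\xi})(z)$ are the Fourier coefficients
of $k(z-\cdot)f$. By the Hausdorff--Young inequality,
$$
\sum_\xi|\db^{-1}(fe_{-\xi})(z)|^4\le\bigl(|k|^{4/3}*|f|^{4/3}\bigr)^3(z).
$$
Convolution with $|k|^{4/3}$ maps $L^{3/2}$ to $L^3$ by the
Hardy--Littlewood--Sobolev inequality. This gives the first claim, and the last
one follows by compactness.

In the second claim we may, by density, take $f,g$ to be trigonometric
polynomials. We may then approximate the kernel of $G$ in $L^1$, uniformly in $a,b$, by trigonometric
polynomials of bounded degree. After that $GV_fG=0$ for large $\xi$, because $V_f$ shifts
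frequencies by $\pm\xi+O(1)$.\qed

Write $V=V_u$ and suppose that $\|(GV)^2\|\le1/4$. Separating mean values, we see that the equation
$(\diag(\db+a,\partial+b)+V)\tilde m=g$ is equivalent to
\begin{equation}
\label{LS}
\tilde m=(1+GV)^{-1}(\la\tilde m\ra+Gg),\qquad
M\la\tilde m\ra=\la g\ra-\la V(1+GV)^{-1}Gg\ra,
\end{equation}
where $M$ is the $2\times2$ matrix
\begin{equation}
\label{M}
M(a,b)=\diag(a,b)+\la V\ra-\la VGV\ra+\sum_{l\ge2}(-1)^l\la V(GV)^l\ra .
\end{equation}
The terms with odd $l$ are diagonal, and those with even $l$ are off-diagonal. We have
$\la V\ra_{21}=\hat u(\xi)$ and $\la VGV\ra=O(q_u(\xi))$. The last sum is $O(q_u(\xi)^2)$,
by H\"older's inequality with exponents $4,2,4$. The constants depend only on $\|u\|_2$.

Let $K\subset L^2$ be compact. By Lemma \ref{small}, there are $r>0$ and $N$ with the following
property. For $u$ in the $r$-neighborhood $U$ of $K$ and for $|\xi|\ge N$, we have $\|(GV)^2\|\le1/4$,
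and $|\hat u(\xi)|+q_u(\xi)$ is less than any prescribed constant. We take this
constant so small that the entries of $M-\diag(a,b)$ are at most $\rho/100$.
Then $F=\det M$ is holomorphic in $(a,b)$, its zeros are the points of $\Gamma(u)$ in
the bidisc, and
\begin{equation}
\label{F}
|F(a,b)-ab|\le\rho^2/20 .
\end{equation}
Since $L^j=L$, we have $M(\bar b,\bar a)=M(a,b)^j$. Hence
\begin{equation}
\label{real}
F(\bar b,\bar a)=\overline{F(a,b)},\qquad F(a,\bar a)=|M_{11}|^2+|M_{21}|^2 .
\end{equation}

By Rouch\'e's theorem, for $\rho/2<|b|<2\rho$ the function $F(\cdot,b)$ has exactly one
zero $h=h_u(\lambda)$. It is simple and $|h|<\rho/4$. It depends holomorphically on $\lambda$
and real analytically on $u\in U$. By (\ref{LS}) and its transpose, $L_{\lambda,h}$ has right
and left null vectors $m$ and $m^\vee$ whose first components are $1+O(q_u(\xi))$ in $L^4$.
So we may normalize them by $\la m_1\ra=\la m_1^\vee m_1\ra=1$. We use these
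functions for $\lambda$ in the set
$$
O_N=\bigcup_{|\xi|\ge N}\{\lambda:|\lambda+\xi|=\rho\}.
$$

\begin{lemma}
\label{ham}
{\rm (a)} The differential of $h_u(\lambda)$ in $u$ is
$\delta h=\la m_1^\vee m_2\,\delta\bar u-m_2^\vee m_1\,\delta u\ra$.

{\rm (b)} The functionals $h(\lambda)$ and $\overline{h(\lambda)}$, $\lambda\in O_N$, pairwise commute on $U$ with respect to the
Poisson bracket $\{f,g\}=i\la f_ug_{\bar u}-f_{\bar u}g_u\ra$.

{\rm (c)} As $\lambda\to\infty$ in $O_N$, the formal series of \S\ref{sec2} are asymptotic
expansions of $h$ and, in $L^4$, of $m$ and $m^\vee$. This holds uniformly for $u$ in bounded
subsets of $C^\infty(T)$.
\end{lemma}

{\sc Proof.} (a) Differentiate $L_{\lambda,h}m=0$ and pair the result with $m^\vee$.

(b) By continuity we may assume that $u$ is smooth. Let $\Psi,\Phi$ and $\Psi',\Phi'$ be the
Floquet solutions at $\lambda\ne\lambda'$. By (a), $\{h(\lambda),h(\lambda')\}$ is a
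constant multiple of $\int_T\Phi'Z\Psi\wedge\Phi Z\Psi'$. The two forms are closed
and have reciprocal multipliers. These multipliers are trivial only if
$(\lambda-\lambda',h-h')=(\xi,-\bar\xi)$ with $\xi\in\Lambda^*$, which is impossible
because $|h-h'|<\rho/2$. A closed form with nontrivial multipliers has a primitive
with the same multipliers, so the integral vanishes by the Stokes theorem.

For $\overline{h(\lambda')}$ we use the $j$-conjugates of $\Psi',\Phi'$, whose exponents are
$(\bar h',\bar\lambda')$. The multipliers are again nontrivial, since
$\lambda-\bar h'\notin\Lambda^*$.

(c) For any $s$, sufficiently long truncations $m^{(s)},h^{(s)}$ of the series satisfy
$L_{\lambda,h^{(s)}}m^{(s)}=O(|\lambda|^{-s})$ and $\la m^{(s)}_1\ra=1$. By (\ref{LS}),
$F(h^{(s)},b)=O(|\lambda|^{-s})$. By (\ref{F}) and the minimum principle,
$|F(a,b)|\ge c|a-h|$ for $|a|\le\rho=|b|$. Hence $h-h^{(s)}=O(|\lambda|^{-s})$.
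Since $|M_{22}|\ge\rho/2$, formulas (\ref{LS}) now give
$\|m-m^{(s)}\|_4=O(|\lambda|^{-s})$. The row $m^\vee$ is treated in the same way.\qed

\section{Isospectral sets}
\label{sec4}

Let $u_0$ be smooth, and let $N_0$ be so large that $h_{u_0}$ is defined on $O_{N_0}$. Put
$$
\I=\I(u_0,N_0)=\{u\in L^2(T):\ (\lambda,h_{u_0}(\lambda))\in\Gamma(u)\ \mbox{ for all }\lambda\in O_{N_0}\}.
$$
If $u\in\I$, then $h_u=h_{u_0}$ wherever both are defined on $O_{N_0}$.

\begin{proposition}
\label{iso}
{\rm (a)} If $u\in\I$, then $\|u\|_2=\|u_0\|_2$.

{\rm (b)} A subset of $\I$ which is precompact in $L^2$ is bounded in $C^\infty(T)$.

{\rm (c)} Let $u_k\in\I$, and let $|u_k|^2dxdy$ converge weakly to a measure $\nu$ all of whose
atoms are smaller than $\pi$. Then a subsequence of $u_k$ converges in $L^2$ to an element of $\I$.
\end{proposition}

{\sc Proof of} (a). Take $\lambda=\rho-\xi$ with large $\xi$. At $a=h_u(\lambda)$ we have
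$M_{11}=M_{12}M_{21}/M_{22}$. So (\ref{M}) gives
$$
h_u(\lambda)=-\sum_{\eta\in\Lambda^*}\frac{|\hat u(\eta)|^2}{\eta+\lambda}
+O\bigl(|\hat u(\xi)|^2+q_u(\xi)^2\bigr).
$$
Multiply by $\lambda$ and average over $N\le|\xi|<2N$. By the Cauchy--Schwarz inequality, the error contributes
$O\bigl(N^{-1}+\|q_u\|^2_{\ell^4(|\xi|\ge N)}\bigr)$, which tends to zero. The average of
$\lambda/(\eta+\lambda)$ is bounded uniformly in $\eta$ and $N$, and it tends to $1$ for each
$\eta$. Thus the averages of $\lambda h_u(\lambda)$ tend to $-\|u\|_2^2$. They are the same for $u$ and $u_0$.

\medskip

{\sc Proof of} (b). Let $K\subset\I$ be precompact, with $u_0\in K$. Let $u\in K$, and let
$\xi$ be large. We mark objects related to $u_0$ by the index $0$.

We first compare the sizes of the handles. By the identity theorem, $F$ vanishes on the
whole graph $a=h_{u_0}$ over the annulus $\rho/2<|b|<2\rho$. Hence $F/F^0$ is holomorphic in the part
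$|b|>\rho/2$ of the bidisc. By (\ref{real}), it is also holomorphic in the part $|a|>\rho/2$. By Hartogs' theorem,
it is holomorphic in the whole bidisc. Now (\ref{F}) and the maximum principle give
$|F|\le2|F^0|$ for $|a|,|b|\le\rho$.

By Brouwer's theorem, there is an $a$ with $|a|\le\rho$ and $M^0_{11}(a,\bar a)=0$. At
this point (\ref{real}) gives $|M_{21}|^2\le2|M^0_{21}|^2$. Putting
$E_u(\xi)=\sup_{a,b}|M_{21}-\hat u(\xi)|$, we obtain
\begin{equation}
\label{compare}
|\hat u(\xi)|\le E_u(\xi)+\sqrt2\,\bigl(|\hat u_0(\xi)|+E_{u_0}(\xi)\bigr).
\end{equation}

Next we estimate $E_u$. Split $u=u_{<R}+u_{\ge R}$ according to the modulus of the frequency, and put
$\tau_u(R)=\|u_{\ge R}\|_2$. The set $K'$ of all functions $u,u_{<R},u_{\ge R}$ with $u\in K$, $R>0$
is precompact. So for large $N$ and $|\xi|\ge N$ we have $\|GV_fGV_g\|\le1/4$ for all $f,g\in K'$. Moreover,
$$
\varepsilon(N):=\sup_{f\in K'}\|q_f\|_{\ell^4(|\xi|\ge N)}\to0\qquad\mbox{as }N\to\infty .
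$$

Consider the term of (\ref{M}) with an even $l\ge2$. Let $|\xi|\ge N$ and $R=N/(l+1)$. If all
$l+1$ copies of $u$ are replaced by $u_{<R}$, the term vanishes, because
their frequencies cannot add up to $\xi$. By telescoping, the term is therefore a sum of $l+1$
expressions
$$
\la V_{f_0}GV_{f_1}G\cdots GV_{f_l}\ra ,
$$
in which all $f_i\in K'$ and one of them is $u_{\ge R}$. Such an expression is at most
$$
C\,q_{f_0}(\xi)\,q_{f_l}(\xi)\,\|f_1\|_2\,\|GV_{f_2}\cdots GV_{f_{l-1}}\| .
$$
If $u_{\ge R}$ is $f_0$ or $f_l$, we use $\|q_{u_{\ge R}}\|_{\ell^4}\le C\tau_u(R)$.
Otherwise we bound the factor containing $u_{\ge R}$ by $C\tau_u(R)$. We group the other operators in
consecutive pairs, and at most two of them remain unpaired. In all cases the norm
in $\ell^2(|\xi|\ge N)$ is at most $C2^{-l}\varepsilon(N)\tau_u(R)$. Thus
$$
\|E_u\|_{\ell^2(|\xi|\ge N)}\le C\varepsilon(N)\sum_{l\ge2}(l+1)2^{-l}\,
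\tau_u\Bigl(\frac N{l+1}\Bigr).
$$

For the smooth function $u_0$ the right-hand side decays faster than any power of $N$. So by
(\ref{compare}), for every $s$ and all large $N$,
$$
\tau_u(N)\le C_sN^{-s}+C\varepsilon(N)\sum_{l\ge2}(l+1)2^{-l}\,
\tau_u\Bigl(\frac N{l+1}\Bigr).
$$
Choose $N_s$ such that $C\varepsilon(N_s)\sum(l+1)^{s+1}2^{-l}\le1/2$. For $D>0$, the finite quantity
$Y_D=\sup_{N>0}\min(N,D)^s\tau_u(N)$ then satisfies
$$
Y_D\le C_s+N_s^s\|u\|_2+Y_D/2 .
$$
Letting $D\to\infty$, we get $\tau_u(N)\le C'_sN^{-s}$, uniformly in $u\in K$.

\medskip

{\sc Proof of} (c). Let ${\cal C}$ be the convolution with $1/(\pi z)$ on $\C$. We need the inequality
\begin{equation}
\label{bar}
\|w\,{\cal C}\,w\|_{L^2(\C)\to L^2(\C)}\le\Bigl(\frac1\pi\int w^4dxdy\Bigr)^{1/2},
\qquad 0\le w\in L^4(\C).
\end{equation}
Both sides are continuous in $w\in L^4$, so we may assume that $w^4|dz|^2$ is a smooth
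metric on the sphere. By conformal covariance, the inverse of its Dirac operator is
unitarily equivalent to the off-diagonal matrix with entries $-\frac12w{\cal C}w$ and
$\frac12w\bar{\cal C}w$. B\"ar's theorem \cite{B} states that every Dirac eigenvalue $\mu$ of a
metric on $S^2$ satisfies $\mu^2\,\mathrm{Area}\ge4\pi$. This is (\ref{bar}).

Pass to a subsequence such that $u_k\to u$ weakly in $L^2$. It suffices to show that $u\in\I$, for then
(a) gives $\|u_k\|_2=\|u\|_2$ and the convergence is strong.

Fix $\lambda\in O_{N_0}$ and $\kappa=h_{u_0}(\lambda)$. Let $m^{(k)}$ be a null vector of
$L_{\lambda,\kappa}$ for the potential $u_k$, with $\|m^{(k)}\|_4=1$. These vectors are bounded in $W^{1,4/3}$.
So a subsequence converges in $L^2$ to a null vector $m$ for the potential $u$. We must show that $m\ne0$.

Suppose that $m=0$. Every point of $T$ lies in a disc $D$ such that $\int_D|u_k|^2dxdy\le\theta^2\pi$
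for some $\theta<1$ and all large $k$. For $\vartheta\in C_0^\infty(D)$, the function $f=\vartheta m^{(k)}$ satisfies
$$
f_1={\cal C}(\bar u_kf_2+g_1),\qquad f_2=\bar{\cal C}(-u_kf_1+g_2),
$$
where $g\to0$ in $L^{4/3}$ as $k\to\infty$. Take $w=|u_k|^{1/2}$ on $D$ and $w=0$ elsewhere. By
(\ref{bar}),
$$
\|wf\|_2\le\theta\|wf\|_2+C\|g\|_{4/3}.
$$
Hence $\|u_kf\|_{4/3}\le\|w\|_4\|wf\|_2\to0$, and so $\|f\|_4\to0$. By a partition of
unity $\|m^{(k)}\|_4\to0$, a contradiction.\qed

\section{The Cauchy problem for potentials}
\label{sec5}

\begin{lemma}
\label{transport}
Let $u$ be a smooth solution of (\ref{ds}) on an interval. A Floquet solution of
$L\psi=0$ given at one moment extends uniquely to a smooth family on this interval with
the same multipliers such that $L\psi=0$ and $\psi_t=A\psi$. The same holds for the equations
$\varphi L=0$, $\varphi_t=-\varphi B$. In particular, $\Gamma(u)$ does not depend on $t$.
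\end{lemma}

{\sc Proof.} On functions with given multipliers, $L$ is elliptic of index zero.
Near any moment we can choose linear maps $\iota:\C^d\to C^\infty$ and $p:C^\infty\to\C^d$,
independent of $t$, such that there is an inverse
$$
\begin{pmatrix}L&\iota\\p&0\end{pmatrix}^{-1}=
\begin{pmatrix}E&E_+\\E_-&-Y\end{pmatrix}
$$
depending smoothly on $t$. Then $LE_+=\iota Y$, $E_-L=Yp$, $pE_+=1$ and $E_-\iota=1$. Moreover, $p$ maps
$\ker L$ isomorphically onto $\ker Y$, with inverse $E_+$. By Proposition \ref{triple},
$$
Y_t=E_-L_tE_+=(E_-B\iota)Y-Y(pAE_+).
$$
So the linear equation $c_t=(pAE_+)c$ preserves the condition $Yc=0$. For such a solution $c$ and $\psi=E_+c$, the
difference $\psi_t-A\psi$ is annihilated by both $L$ and $p$, and hence vanishes. Conversely,
for any family as in the lemma, $c=p\psi$ solves this linear equation. For $\varphi$ we
use the transposed identity.\qed

\begin{theorem}
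\label{cauchy}
For every polynomial $P$ and every $u_0\in C^\infty(T)$, equation (\ref{ds}) has a unique
maximal smooth solution $u(t)$, $t_-<t<t_+$, with $u(0)=u_0$. It conserves $\Gamma(u)$ and
$\int_T|u|^2dxdy$. If $t_\pm$ is finite and $t_k\to t_\pm$, then every weak limit of
the measures $|u(t_k)|^2dxdy$ has an atom of mass at least $\pi$. In particular, the solution is global if
$\int_T|u_0|^2dxdy<\pi$.

The time of existence is bounded below uniformly for initial data in any subset of $\I(u_0,N_0)$
which is compact in $L^2$.
\end{theorem}

{\sc Proof.} Let $K\subset\I(u_0,N_0)$ be compact. Choose its $r$-neighborhood $U$ and $N_1\ge N_0$ as
in \S\ref{sec3}, with $r^2\,\mathrm{Area}(T)<\pi$. The functions $|v|^2$, $v\in K$, are uniformly
integrable. So weak limits of the measures $|u|^2dxdy$ with $u\in U$ have only atoms smaller than $\pi$. By
Proposition \ref{iso}, the set ${\cal B}=\I(u_0,N_1)\cap U$ is precompact in $L^2$ and bounded in $C^\infty$.

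Fix $0\ne\xi_0\in\Lambda^*$. For large integers $N$ put $\lambda_k=kN\xi_0+\rho$,
$k=1,\dots,n+1$, and define $c_k$ by the Vandermonde system
$$
\sum_kc_k\lambda_k^{-l-1}=\res(P\lambda^{-l-1}),\qquad l=0,\dots,n .
$$
Then $c_k=O(N^{n+1})$. Put $H_N=\sum c_kh_u(\lambda_k)$ and
$$
X_N(u)=\frac{\delta(H_N-\bar H_N)}{\delta\bar u}
=\sum_kc_k(m_2m_1^\vee)(\lambda_k)+\overline{\sum_kc_k(m_1m_2^\vee)(\lambda_k)} .
$$
This is a real analytic Hamiltonian vector field on $U\subset L^2$. By Lemma \ref{ham}(c),
\begin{equation}
\label{approx}
\sup_{u\in{\cal B}}\|X_N(u)-X_P(u)\|_2=O(1/N).
\end{equation}
By Lemma \ref{ham}(b), the fields $X_N$ commute with each other, and their flows $g_N^t$ conserve
$h_u(\lambda)$ for $\lambda\in O_{N_1}$.

A trajectory of $X_N$ which starts in $K$ therefore lies in ${\cal B}$ as long as it stays in $U$. By
(\ref{approx}), its speed is bounded independently of $N$. So it exists for $|t|\le\delta$, where
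$\delta>0$ depends only on $K$. By the Arzel\`a--Ascoli theorem, a subsequence of these trajectories
converges in $C([-\delta,\delta],C^\infty(T))$. By (\ref{approx}), the limit solves (\ref{ds}). It is smooth in $t$
because $X_P$ is a continuous polynomial map of $C^\infty(T)$.

To prove uniqueness, let $u(s)$, $|s|\le s_0$, be any smooth solution with $u(0)=u_0$. By Lemma
\ref{transport} it lies in $\I(u_0,N_0)$, so we may include it in $K$. In the identity
$dg_N^t(v)X_{N'}(v)=X_{N'}(g_N^tv)$, $v\in K$, let $N'\to\infty$. By (\ref{approx}), the same identity holds for
$X_P$. Hence, for small $t$ and for $s$ between $0$ and $t$,
$$
\frac d{ds}\,g_N^{t-s}(u(s))=(X_P-X_N)\bigl(g_N^{t-s}(u(s))\bigr)=O(1/N).
$$
Thus $u(t)=\lim g_N^t(u_0)$, which proves uniqueness.

The conservation laws follow from Lemma \ref{transport} and Proposition \ref{iso}(a).
Finally, let $t_k\to t_\pm$ with $t_\pm$ finite, and suppose that some weak limit has no atom of mass at least $\pi$. By
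Proposition \ref{iso}(c), a subsequence of $u(t_k)$ lies in a compact subset of $\I(u_0,N_0)$. Then the
solution extends beyond $t_\pm$, a contradiction.\qed

\section{Deformations of tori}
\label{sec6}

Every orientation preserving M\"obius transformation of $S^4=\HH\cup\{\infty\}$ is a composition of
similarities $S\to aSb+c$ and at most one inversion $S\to-S^{-1}$. A similarity acts on a
representation by $\hat\psi\to\hat\psi b$, $\hat\varphi\to a\hat\varphi$. If $S$ has no zeros, the
inversion acts by the Moutard transformation (cf. \cite{MT,T2}):
\begin{equation}
\label{inv}
\tilde S=-S^{-1},\quad \hat\psi\to\hat\psi S^{-1},\quad\hat\varphi\to S^{-1}\hat\varphi,\quad
\tilde u=u+iQ_{21},\quad\mbox{where }Q=\hat\psi S^{-1}\hat\varphi .
\end{equation}
These actions do not change $\chi$.

\begin{theorem}
\label{local}
For every $P$ and every representation, the system (\ref{flow}) has a unique smooth solution which
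starts from it and consists of representations with the same character. The solution exists as long as
$u(t)$ does. The maps $S(t)$ are closed conformal tori with the same $\W$ and the same spectral curve.
If $S(0)$ is an immersion, so is $S(t)$ for small $t$.

Constant gauges and orientation preserving M\"obius transformations which keep the tori in $\R^4$ map solutions to solutions.
They also preserve the condition $u\in\I(u_0,N_0)$, provided that $N_0$ is large enough in terms of $\chi$.
\end{theorem}

{\sc Proof.} Theorem \ref{cauchy} and Lemma \ref{transport} give $u,\psi,\varphi$. We define $S(t)$ by
integrating the last equation of (\ref{flow}). By Proposition \ref{triple}, $S(t)$ is periodic and
$dS=\hat\varphi Z\hat\psi$ for all $t$. The conservation laws are those of Theorem \ref{cauchy}.

The claims about gauges and similarities are immediate from the definitions, so we turn to the inversion. Let $\Psi,\Phi$
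be any formal or genuine solutions of $L\Psi=0$, $\Phi L=0$. Let $\alpha,\beta$ be primitives of
$\hat\varphi Z\Psi$ and $\Phi Z\hat\psi$. Put
$$
\tilde\Psi=\Psi-\hat\psi S^{-1}\alpha,\qquad\tilde\Phi=\Phi-\beta S^{-1}\hat\varphi .
$$
Differentiating and using $dS=\hat\varphi Z\hat\psi$, we find
$L\tilde\Psi=(iQ_{12}\tilde\Psi_2,-iQ_{21}\tilde\Psi_1)^t$. Since $Q_{12}=-\bar Q_{21}$, this says that
$\tilde L\tilde\Psi=0$. Likewise $\tilde\Phi\tilde L=0$. The case $\Psi=\Phi=0$, with constant $\alpha,\beta$, shows that
(\ref{inv}) is a representation. Furthermore,
$$
d(S^{-1}\alpha)=(S^{-1}\hat\varphi)Z\tilde\Psi,\qquad
d(\beta S^{-1})=\tilde\Phi Z(\hat\psi S^{-1}),
$$
$$
\tilde\Phi Z\tilde\Psi=\Phi Z\Psi-d(\beta S^{-1}\alpha).
$$

Apply this to the series of \S\ref{sec2}. There $\alpha,\beta=O(\lambda^{-1})$, and the last formula
shows that the normalization $\la m_1^\vee m_1\ra=1$ is kept. By uniqueness, $\tilde\Psi$ and
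$\tilde\Phi$ are the series for $\tilde u$, up to reciprocal scalar factors which cancel in
(\ref{flow}). Their primitives are $\tilde\alpha=S^{-1}\alpha$ and $\tilde\beta=\beta S^{-1}$. Now (\ref{flow}) and the Leibniz rule give
$$
\tilde S_t=\RR(\tilde\alpha\tilde\beta),\quad
(\hat\psi S^{-1})_t=\RR(\tilde\Psi\tilde\beta),\quad
(S^{-1}\hat\varphi)_t=\RR(\tilde\alpha\tilde\Phi),\quad
Q_t=\RR(\Psi\Phi-\tilde\Psi\tilde\Phi).
$$
The last equality yields $\tilde u_t=-i\RR(\tilde\Psi\tilde\Phi)_{21}$. So the inverted family solves (\ref{flow}).

Finally, let $\Psi$ be a genuine Floquet solution with exponents $(\lambda,h_{u_0}(\lambda))$.
Since $h_{u_0}$ is bounded, its multipliers differ from $\chi$ for large $\lambda$. So we may take
$\alpha$ with the same nontrivial multipliers as $\hat\varphi Z\Psi$. Then $\tilde\Psi$ has the multipliers of
$\Psi$. If $\tilde\Psi=0$, then $S^{-1}\alpha$ is constant and hence zero, which gives $\Psi=0$. Therefore
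$u\in\I$ implies $\tilde u\in\I$.\qed

By a {\it $P$-deformation} in $S^4$ with character $\chi$ we mean a smooth family of conformal
immersions $S(t):T\to S^4$ with the following property: near each moment, its image under a fixed orientation preserving M\"obius
transformation lies in $\R^4$ and comes from a solution of (\ref{flow}) with character $\chi$. By
Proposition \ref{rep} and Theorem \ref{local}, the choice of the transformation does not matter. For the same reason there is a unique maximal
$P$-deformation with given $S(0)$ and $\chi$.

We shall use the following known facts about tori in $\R^4$. In (ii) and (iii), a branched conformal immersion is understood
to be of class $W^{2,2}$, with square integrable second fundamental form, as in \cite{KL}.

\begin{itemize}
\item[(i)]
An immersed torus with $\W\le8\pi$ is embedded (\cite{LY} for $\W<8\pi$, and \cite{LS} for $\W=8\pi$). In particular, its normal bundle is trivial.

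\item[(ii)]
Let $f$ be a branched conformal immersion. Near a point $z_0$ of multiplicity $d(z_0)\ge1$ we have $|f(z)-f(z_0)|\asymp|z-z_0|^{d(z_0)}$.
An inversion centered at $x$ lowers $\W(f)$ by $4\pi\sum_{f(z)=x}d(z)$ \cite[\S3]{KL}.

\item[(iii)]
Let $f_k:T\to\R^4$ be conformal immersions with bounded $\W$. Then a subsequence of suitable M\"obius images of $f_k$ converges,
weakly in $W^{2,2}_{loc}$ outside a finite set, to a branched conformal immersion $T\to\R^4$ \cite[Proposition 4.1]{KL}.
\end{itemize}

The second claim of the next lemma is due to Lamm and Sch\"atzle \cite{LS}.

\begin{lemma}
\label{rigid}
Let $f:T\to\R^4$ be a branched conformal immersion. Then $\W(f)>4\pi$. If $f$ has a branch point and
$\W(f)\le8\pi$, then $f(T)$ is a round sphere.
\end{lemma}

{\sc Proof.} If $\W(f)\le4\pi$, let $z_0$ be any point. In the second case let $z_0$ be the branch point. Invert $f$ at
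$f(z_0)$. By (ii), we get a conformal harmonic map $X$ of $T\setminus\{z_0\}$ which grows like
$|z-z_0|^{-d}$, with $d=1$ and $d=2$ respectively. Thus $X_z=c_1\wp'+c_2\wp+c_3$, where $\wp=\wp(z-z_0)$ and $c_i\in\C^4$.

The identity $X_z\cdot X_z=0$ forces $c_i\cdot c_l=0$ for all $i,l$. So $X_z$ lies in a fixed isotropic
plane, i.e. $X$ is holomorphic for an orthogonal complex structure on $\R^4$. Its coordinates are
elliptic functions whose only pole is $z_0$, of order at most $d$. For $d=1$ they are constant, which is absurd.
For $d=2$ they are affine functions of $\wp$, so $X$ maps onto a plane.\qed

\begin{theorem}
\label{global}
Let $S_0:T\to\R^4$ be a smooth conformal immersion with $\W(S_0)\le8\pi$. Then $S_0$ has a representation. For
every such representation and every polynomial $P$, the $P$-deformation of $S_0$ in $S^4$ exists for all
$t\in\R$ and consists of smooth embedded tori.
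\end{theorem}

{\sc Proof.} By (i) and Proposition \ref{rep}, it remains to prove existence for all time. Let $u_0$ be the initial potential.
Suppose that the maximal deformation ends at a finite moment $t_*$, say $t_*>0$, and let $t_k\uparrow t_*$.

By (iii), after passing to a subsequence, some M\"obius images $f_k=g_kS(t_k)$ converge to a branched conformal
immersion $f$. Composing with a reflection if necessary, we may assume that the $g_k$ preserve orientation. Let $u_k$ be a potential of $f_k$ with
character $\chi$. It is obtained from $u_0$ by finitely many flows, gauges and M\"obius transformations. So by Theorem \ref{local}, all $u_k$
lie in one set $\I=\I(u_0,N_0)$.

We may assume that $|u_k|^2dxdy\to\nu$ weakly. Then $4\nu(T)\le8\pi$. The Willmore integral over a compact set outside the finite
exceptional set is lower semicontinuous under the convergence in (iii). Hence $\W(f)\le4\nu(T\setminus\{z\})$ for every $z\in T$. By
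Lemma \ref{rigid},
$$
4\nu(\{z\})\le8\pi-\W(f)<4\pi .
$$
So Proposition \ref{iso}(c) applies, and a subsequence of $u_k$ lies in a compact subset of $\I$. By
Theorems \ref{cauchy} and \ref{local}, the solutions of (\ref{flow}) starting from $f_k$ at the moments $t_k$ exist for a
time $\delta$ independent of $k$.

Fix $k$ with $t_k+\delta>t_*$, and denote this solution by $S'(t)$. By local uniqueness and continuity,
$S'(t)=g_kS(t)$ for $t_k\le t<t_*$. By the maximality of $t_*$, the map $S'(t_*)$ has a branch point. By
Lemma \ref{rigid}, its image is a round sphere. After a similarity this sphere is
$\{x\in\HH:x^2=-1\}$, which is the set of fixed points of the inversion $x\to-x^{-1}$.

For $t$ near $t_*$ the inversion (\ref{inv}) gives a second solution of (\ref{flow}). At $t=t_*$ the two solutions
represent the same map. Away from the branch points their spinors differ by a factor $\diag(g,\bar g)$ with $g$ holomorphic, as in Proposition
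\ref{rep}. Here $|g|=1$, so this factor is a constant gauge. By uniqueness, $-S'(t)^{-1}=S'(t)$ for all $t$ near $t_*$.
For $t<t_*$ we obtain an immersion of a torus into a two-sphere, which is impossible.\qed

\begin{theorem}
\label{sharp}
For every $P$ of degree $n\ge2$ and every $\varepsilon>0$ there are a lattice $\Lambda$ and a smooth conformal immersion
$\C/\Lambda\to\R^4$, with trivial normal bundle and $\W<8\pi+\varepsilon$, which has a $P$-deformation that acquires a
branch point in finite time.
\end{theorem}

{\sc Proof.} We construct a branched torus whose branch points are removed at once by the flow, and then
run the flow backwards. As in \cite{LS}, we start from a double cover of the sphere.

Flatten a round sphere on a disc of small radius by cutting off its height function. The second derivatives stay bounded. So we get a sphere $Y$
which is $C^1$-close to the round one, has $\W(Y)<4\pi+\varepsilon/4$, and contains a flat disc. We place this disc in the plane $S_{21}=0$ so that
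$S_{11}$ is holomorphic on it. Take a double cover of $Y$ branched at four points $z_1,\dots,z_4$ over the flat
disc. Near each of them $S_{11}=i\zeta^2/2+\mathrm{const}$ in a local coordinate $\zeta$.

Let $\vartheta$ be a cutoff function equal to $1$ near $\zeta=0$, and let $\sigma>0$ be small. Replace $S_{21}=0$ by
$$
S_{21}=-i\sigma\vartheta\,\frac{\bar\zeta^{n+1}}{n+1}\ \mbox{ near }z_1,z_2,\qquad
S_{21}=-i\sigma\vartheta\,\frac{\zeta^{n+1}}{n+1}\ \mbox{ near }z_3,z_4 .
$$
The new map $S$ is an immersion outside the four points. Near them it is given, in the coordinate $\zeta$, by
the potential $0$ and the spinors
\begin{equation}
\label{model}
\psi=(\zeta,\sigma\bar\zeta^n)^t,\ \varphi=(1,0)\quad\mbox{or}\quad
\psi=(1,0)^t,\ \varphi=(\zeta,\sigma\bar\zeta^n),
\end{equation}
respectively. So $S$ induces a smooth conformal structure $\C/\Lambda$, and $\W(S)<8\pi+\varepsilon$ for small $\sigma$.

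The map $G_\psi$ extends smoothly to the four points, and for small $\sigma$ it is uniformly close to that of the double cover.
The round sphere is given by $u=(1+|z|^2)^{-1}$ and $\psi=\varphi^t=u\,(\bar z,1)^t$, so its map $G_\psi$ has degree $-1$.
Hence the pull-back of the tautological bundle by our $G_\psi$ has degree $2$. It therefore has a smooth section
$(s_1,\bar s_2)$ such that $s$ equals the column $\psi$ of (\ref{model}) near the four points, and whose only zeros are the simple zeros at $z_1,z_2$.

For this section the functions $p,u'$ in (\ref{lift}) vanish near the four points. So the construction in Proposition
\ref{rep} yields a smooth representation of $S$. Near the four points $u=0$, and the spinors differ from (\ref{model}) by
factors $\diag(g,\bar g)$ with $g$ holomorphic and nonvanishing.

Let $S(t)$ be the solution of (\ref{flow}) with $S(0)=S$, and put the origin at $z_1$. At $t=0$ we have
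$\psi_1=c_1z+O(z^2)$ and $\psi_2=c_2\bar z^n+O(\bar z^{n+1})$, where $c_1c_2\ne0$. On an open set where $u=0$, the series
$m_2$ and $m_2^\vee$ vanish. By (\ref{AB}), there $(A\psi)_2=(\bar c\,\db^n+\dots)\psi_2$, where $c$ is the leading coefficient of $P$. Thus
$$
\psi_1=c_1z+O(|t|+|z|^2),\qquad \psi_2=n!\,\bar c\,c_2\,t+O(t^2+|z|^2).
$$
Near $(z,t)=(0,0)$, the equation $\psi_2=0$ gives $t=O(|z|^2)$, and then $\psi_1=0$ gives $z=t=0$. The same argument
applies to $\psi$ at $z_2$ and to $\varphi$ at $z_3,z_4$.

So for some $\delta>0$ the maps $S(t)$ with $0<|t|\le\delta$ are immersions. The torus $S(-\delta)$ has trivial normal bundle by
Proposition \ref{rep}, it has the same value of $\W$, and it becomes branched after time $\delta$.\qed

{\sc Remark 1.} In Theorem \ref{global} one cannot replace $S^4$ by $\R^4$, and the size $\pi$ of the atom in Theorem \ref{cauchy}
is attained. Take $\Lambda=2\pi(\Z+i\Z)$, $\lambda_\pm=(1\pm i)/4$, and
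$$
u=|\lambda_\pm|,\qquad\psi=e_{\lambda_+}(1,-u/\lambda_+)^t,\qquad\varphi=e_{\lambda_-}(1,-u/\lambda_-).
$$
This is the Clifford torus, which we center at the origin. For $P=-i\lambda^2$, formulas (\ref{flow}) give $u_t=0$,
$\psi_t=\psi/4$, $\varphi_t=\varphi/4$ and $S(t)=e^{t/2}S(0)$. Invert this family at a point of $S(0)$. The result lies in $\R^4$ for
$t\ne0$ and passes through $\infty$ at $t=0$. As $t\to0$, its potentials converge smoothly outside one point. By (ii), they concentrate exactly the mass $\pi$ at that point.

{\sc Remark 2.} Let $P$ be odd. Substituting $\lambda\to-\lambda$ in (\ref{flow}), one sees that the flow commutes with the reflection
$(u,\psi,\varphi,S)\to(\bar u,\varphi^t,\psi^t,S^t)$, which replaces $\chi$ by $\chi^{-1}$. A torus in $\R^3$ has a representation fixed by this reflection \cite{T1}.
By uniqueness, its deformation stays in $S^3$. So Theorems \ref{local} and \ref{global} also hold for the whole modified Novikov--Veselov hierarchy of smooth tori
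in $S^3$.

\end{document}
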